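\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Question}[section]
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[On the Conley conjecture for symplectic fibrations]{On the Conley conjecture\\ for symplectic fibrations over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


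\begin{abstract}
A closed symplectic manifold satisfies the Conley conjecture when each of its Hamiltonian diffeomorphisms has infinitely many periodic points. We prove the conjecture for every semipositive manifold that fibers, with symplectic fibers, over a surface of positive genus. Examples are $S^2\times T^2$, the product of any monotone manifold with a torus, and all geometrically ruled irrational surfaces. To our knowledge, these are the first uniruled manifolds for which the conjecture is established. No non-degeneracy is assumed, and the proof uses neither index theory nor symplectically degenerate maxima.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{s:introduction}

This paper proves that Hamiltonian diffeomorphisms have infinitely many periodic points on a class of symplectic manifolds that may be covered by holomorphic spheres. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. A smooth function $H:S^1\times M\to\R$, where $S^1=\R/\Z$, generates an isotopy $\phi_H^t$, and $\phi=\phi_H^1$ is called a Hamiltonian diffeomorphism. A fixed point $x$ of $\phi^k$ is \textbf{contractible} when the loop $\phi_H^t(x)$, $t\in[0,k]$, is contractible. One says that $M$ satisfies the \textbf{Conley conjecture} when every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.

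Conley made the conjecture for tori. Salamon and Zehnder \cite{SZ} proved it for weakly non-degenerate maps of symplectically aspherical manifolds. The degenerate case was settled by Franks and Handel \cite{FH} for surfaces of positive genus, by Hingston \cite{Hi} for tori, and by Ginzburg \cite{Gi} for all symplectically aspherical manifolds. Calabi--Yau and negative monotone manifolds followed \cite{GG09, He, CGG, GG12}. These results are subsumed by a theorem of Ginzburg and G\"urel \cite{GG19}: the conjecture holds unless some $A\in\pi_2(M)$ satisfies $\omega(A)>0$ and $c_1(A)>0$. We refer to \cite{GG15} for a survey.

When such a class exists the conjecture may fail, as a generic rotation of $\CP^n$ shows. The method of Hingston and Ginzburg also stops there. It needs a symplectically degenerate maximum, which is in particular an orbit whose Floquet multipliers all equal $1$. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} recently showed that such an orbit forces infinitely many periodic points on any closed symplectic manifold. On a uniruled manifold, however, the known arguments do not produce one. As far as we know, the conjecture has been open for every uniruled manifold for which it is not known to fail, starting with $S^2\times T^2$.

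\subsection{Symplectic fibrations}

By a \textbf{symplectic fibration} over a closed oriented surface $S$ we mean a submersion $M\to S$ whose fibers are connected symplectic submanifolds. Recall that $M$ is \textbf{semipositive} when no $A\in\pi_2(M)$ satisfies both $\omega(A)>0$ and $3-n\leq c_1(A)<0$. This is automatic if $\dim M\leq6$. If $S$ has positive genus, it also holds whenever the fiber is monotone.

\begin{thm}
\label{t:fibration}
Let $(M,\omega)$ be a closed semipositive symplectic manifold admitting a symplectic fibration over a surface of positive genus. Then every Hamiltonian diffeomorphism of $M$ has infinitely many contractible periodic points.
\end{thm}

Thus, within the semipositive range, multiplying by a two-torus repairs every counterexample to the Conley conjecture.

\begin{cor}
\label{c:products}
Let $X$ be a closed connected symplectic manifold which is monotone or has dimension at most $4$, and let $S$ be a closed symplectic surface of positive genus. Then $X\times S$ satisfies the Conley conjecture. In particular, so does $\CP^k\times T^{2l}$ with its standard form, for all $k\geq0$ and $l\geq1$.
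\end{cor}

\begin{exm}
Let $M$ be an $S^2$-bundle over a closed oriented surface $S$, with an arbitrary symplectic form. By the classification of Lalonde and McDuff \cite{LM}, $M$ is a symplectic fibration over $S$, and it is toric when $S$ is a sphere. In the latter case a generic element of the torus has four periodic points. Hence $M$ satisfies the Conley conjecture if and only if $S$ has positive genus.
\hfill\qed
\end{exm}

\subsection{Virtually displaceable manifolds}

The fibration enters the proof through a single property. Fix a Riemannian metric on $M$ and lift it to all covering spaces, which are always taken to be connected. A subset is displaceable when some Hamiltonian diffeomorphism moves its closure off itself. We call $M$ \textbf{virtually displaceable} when, for every $D>0$, it has a finite covering in which all metric balls of radius $D$ are displaceable.

Symplectic fibrations over surfaces of positive genus have this property. So do compact quotients of Hermitian symmetric spaces of non-compact type, and all products with one virtually displaceable factor; see Section~\ref{ss:examples}.

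We denote by $H^k$ the $k$-fold concatenation of $H$, which generates $\phi^k$, and by $\PP(H)$ the set of contractible $1$-periodic orbits of $H$. Given a prime $p$, if $\PP(H)$ is finite we count its elements by means of their local Floer homology:
\[
N(H):=\sum_{x\in\PP(H)}\dim\HF^{\loc}(H,x;\F_p).
\]

\begin{thm}
\label{t:main}
Let $(M,\omega)$ be closed, semipositive and virtually displaceable, let $H$ be a Hamiltonian on $M$, and let $p$ be an odd prime. If $\PP(H^{p^j})$ is finite for all $j\geq0$, then
\[
\lim_{j\to\infty}N(H^{p^j})=\infty.
\]
In any case, infinitely many points of $M$ are contractible fixed points of some iterate $\phi^{p^j}$.
\end{thm}

Semipositivity is assumed in order to have the classical construction of Floer theory over $\F_p$ at our disposal. We expect that it can be removed with the foundations used in \cite{BSWX}, but we do not claim this here.

\subsection{Zoll contact manifolds}

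A closed contact manifold $(\Sigma,\lambda)$ is Zoll when its Reeb flow defines a free circle action. The space of Reeb orbits is then a symplectic manifold $M$, and every isotopy of $\Sigma$ preserving $\lambda$ covers a Hamiltonian isotopy of $M$. On the round sphere $S^{2n-1}$, a generic unitary map acts on the space of Reeb orbits with only $n$ periodic points. Theorem~\ref{t:main} rules out this behavior for the bases considered above.

\begin{cor}
\label{c:Zoll}
Let $(\Sigma,\lambda)$ be a Zoll contact manifold whose base is semipositive and virtually displaceable, and let $\psi$ be the time-one map of an isotopy preserving $\lambda$. Then infinitely many Reeb orbits are mapped to themselves by some iterate of $\psi$.
\end{cor}

We have not been able to prove the analogous statement for arbitrary Reeb flows. For aspherical bases, results in this direction are due to Ginzburg, G\"urel and Macarini \cite{GGMac}.

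\begin{quest}
For $(\Sigma,\lambda)$ as in Corollary~\ref{c:Zoll}, does every contact form with the same kernel as $\lambda$ have infinitely many closed Reeb orbits?
\end{quest}

\subsection{General perspective}

Our starting point is the Lusternik--Schnirelmann principle behind the spectral characterization of Besse and Zoll flows by Ginzburg, G\"urel and Mazzucchelli \cite{GGM}. If a cohomology class fails to lower a spectral invariant, then the corresponding set of periodic orbits carries that class, and in particular is large. They suggest developing this principle in Floer theory. We use an asymptotic form of it, with the fundamental group in the role of the cohomology class.

Suppose that $\phi$ has finitely many periodic points. Then no topology can be created by $\phi^k$, for $k=p^j$, within an action window of length $\epsilon k$. More precisely, in such a window Floer homology is the sum of the local Floer homologies, on $M$ and on all its finite coverings at once. This comes from the equivariant pair-of-pants product of Seidel \cite{Se} and Shelukhin--Zhao \cite{ShZ}, as used by Shelukhin \cite{Sh}. The observation that the \emph{shortest} bar grows under iteration is due to \c{C}ineli, Ginzburg and G\"urel \cite{CiGG}, in the non-degenerate case with $p=2$.

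It follows that, on a large covering, the unit splits into classes supported in displaceable balls. This splitting is only valid in a window much shorter than the displacement energy, so it is not yet a contradiction. The new point is that the Frobenius map $\xi\mapsto\xi^p$ multiplies the length of the window by $p$ \emph{without enlarging the supports}. After enough steps the window exceeds the displacement energy, and the spectral invariant of the unit falls below its own asymptotic value.

Displacement also plays the decisive role in the arguments of \cite{Hi, Gi}, where it is applied to a small ball around one fixed point. Our notion of support is in the spirit of the partial quasi-states of Entov and Polterovich \cite{EP} and of the product on relative symplectic cohomology of Tonkonog and Varolgunes \cite{TV}. What we need in addition is that supports behave well under products even though they are not invariant under $\phi$. This is Lemma~\ref{l:product}.

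\subsection{Organization of the paper}
Section~\ref{s:Floer} collects the facts from Floer theory that we quote, and derives the growth of the action gap. In Section~\ref{s:supports} we define supports of Floer classes and prove their three basic properties. Section~\ref{s:coverings} deals with finite coverings. Theorems~\ref{t:main} and~\ref{t:fibration} are proved in Section~\ref{s:proof}.

\section{Truncated Floer homology}
\label{s:Floer}

\subsection{Conventions and standard properties}

From now on $(M,\omega)$ is closed and semipositive, and $p$ is an odd prime. Let $\Lambda$ be the field of formal series $\sum_i a_iT^{\lambda_i}$ with $a_i\in\F_p$ and real exponents $\lambda_i\to\infty$. The series with non-negative exponents form a valuation ring $\Lambda_0$, with maximal ideal $\mm$. We write $\QH(M)=H_*(M;\Lambda)$ for quantum homology and $\one$ for its unit. All homology groups are $\Z/2$-graded, in such a way that $\one$ is even.

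The action of a loop $x$ with capping $v$ is $\int H(t,x(t))\,dt-\int v^*\omega$. For a non-degenerate Hamiltonian $G$, let $C(G)$ be the free $\Lambda_0$-module generated by $\PP(G)$. Its differential $d$ counts rigid Floer trajectories. Here and below, a solution along which the action drops by $a$ is counted with weight $\pm T^a$. For an arbitrary Hamiltonian $H$ and $\ell\in(0,\infty]$, we set
\[
\HF^\ell(H):=\varinjlim_{G>H}H_*\big(C(G)/T^\ell C(G)\big),
\]
where $T^\infty=0$ and the limit is taken over non-degenerate $G$ decreasing to $H$. This $\Lambda_0$-module is annihilated by $T^\ell$. It is the Floer homology of $H$ with coefficients in $\Lambda$ in the action window $[-\ell,0)$. The limit absorbs the arbitrarily small losses of action caused by perturbations.

We use the following standard properties; see \cite{HS}, \cite[Chapter~12]{MS}, \cite{UZ} and \cite{Sh}.

\smallskip
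\noindent\textbf{(F1)} For $\ell<L\leq\infty$ there is an exact sequence
\[
\HF^{L-\ell}(H)\xrightarrow{\ T^\ell\ }\HF^L(H)\longrightarrow\HF^\ell(H)\xrightarrow{\ \partial_{L,\ell}\ }\HF^{L-\ell}(H),
\]
where the middle map is the reduction and $\partial_{L,\ell}[z]=[T^{-\ell}dz]$. We write $\xi\equiv\xi'\bmod T^\ell$ when two classes have the same reduction in $\HF^\ell(H)$.

\smallskip
\noindent\textbf{(F2)} For $H\geq K$ there are functorial continuation maps $\HF^\ell(H)\to\HF^\ell(K)$, which commute with the maps in (F1). Adding a constant to $H$ does not change $\HF^\ell(H)$, and for a constant $s\geq0$ the continuation map from $H+s$ to $H$ is the multiplication by $T^s$.

\smallskip
\noindent\textbf{(F3)} Reparametrizing time does not affect $\HF^\ell$, so we may assume that Hamiltonians vanish for $t$ near $0$ and form their concatenations $H\natural K$. The pair-of-pants product
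\[
\HF^\ell(H)\otimes_{\Lambda_0}\HF^\ell(K)\to\HF^\ell(H\natural K)
\]
is associative and compatible with reduction and continuation. For $a>0$, the product with $T^a\one\in\HF^\infty(0)=H_*(M;\mm)$ is the multiplication by $T^a$. The rotation of loops by $1/p$ induces an automorphism $\tau$ of $\HF^\ell(H^p)$, which cyclically permutes the factors of any product $\xi_1\cdots\xi_p$ of even classes $\xi_i\in\HF^\ell(H)$.

\smallskip
\noindent\textbf{(F4)} There is a map $\Phi:\HF^\infty(H)\to\QH(M)$, compatible with products and continuation, whose kernel is the torsion submodule. The \textbf{spectral invariant} of the unit is
\[
c(H):=\inf\big\{a\in\R\ \big|\ T^a\one\in\Phi(\HF^\infty(H))\big\}.
\]
It satisfies $c(H+s)=c(H)+s$ and $c(H)\geq\int_0^1\min H_t\,dt$. If $\hat H$ is the lift of $H$ to a finite covering, then
\begin{align}
\label{e:transfer}
c(\hat H)\leq c(H),
\end{align}
because sending an orbit to the sum of its lifts is a chain map which takes the unit to the unit.

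\smallskip
\noindent\textbf{(F5)} If $f:M\to\R$ has displaceable support, there is $E_0>0$ such that, for all $s\in\R$, we have $c(sf)<E_0$ and $T^{E_0}$ annihilates the torsion of $\HF^\infty(sf)$. These are Usher's bounds for the spectral invariant \cite{Us10} and for the boundary depth \cite{Us13} in terms of the displacement energy.

\subsection{Isolated periodic orbits}
\label{ss:isolated}

Assume that $\PP(H)$ is finite. We recall from \cite{Sh}, and from \cite{AL} in the semipositive case, how $\HF^\ell(H)$ is computed from local Floer homology.

Let $G$ be a sufficiently small non-degenerate perturbation of $H$. Each orbit in $\PP(G)$ is close to a unique orbit in $\PP(H)$, which we call its parent. A Floer trajectory of $G$ either stays close to a single parent, or has energy bounded below by a positive constant independent of $G$. We rescale each generator of $C(G)$ by a small power of $T$, so that it is assigned the action of its parent. The rescaled generators span a complex $C'(G)\subset C(G)\otimes\Lambda$ with
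\begin{align}
\label{e:lattices}
T^\eta C(G)\subset C'(G)\subset T^{-\eta}C(G),
\end{align}
where $\eta\to0$ as $G\to H$. Its differential has the form $d_0+T^\epsilon d_1$. Here $d_0$ is the direct sum of the differentials of the local Floer complexes, and $\epsilon=\epsilon(H)>0$.

For each local complex we choose an inclusion $\iota_0$ of its homology and a deformation retraction onto it, with homotopy $h$. The homological perturbation lemma gives a differential $d_H$, divisible by $T^\epsilon$, on the free module of rank $N(H)$
\[
C_H:=\bigoplus_{x\in\PP(H)}\HF^\loc(H,x;\F_p)\otimes\Lambda_0,
\]
together with a homotopy equivalence
\begin{align}
\label{e:iota}
\iota=\sum_{i\geq0}(-T^\epsilon hd_1)^i\iota_0:C_H\to C'(G).
\end{align}
Up to isomorphism, $(C_H,d_H)$ does not depend on the choices, and
\[
\HF^\ell(H)\cong H_*\big(\mm C_H/T^\ell\mm C_H\big).
\]

We say that $H$ \textbf{has gap} $L$ when $d_H$ is divisible by $T^L$. In this case, for $\ell\leq\ell'\leq L$,
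\begin{align}
\label{e:onto}
\HF^{\ell'}(H)\to\HF^\ell(H)\quad\text{is onto, with kernel }T^\ell\,\HF^{\ell'}(H).
\end{align}

A finite covering $\hat M\to M$ is again semipositive. Its contractible orbits and the Floer trajectories between them are exactly the lifts of those of $M$. Hence all the above choices can be lifted, the lift $\hat H$ has gap $\epsilon(H)$, and $N(\hat H)$ is $N(H)$ times the degree of the covering.

\subsection{Growth of the gap}

Let $R$ and $R'$ be the rings defined as $\Lambda_0$, but with coefficients $a_i$ in $\F_p[[u]]$ and $\F_p((u))$ respectively. Over the valuation rings $\Lambda_0$ and $R'$, a free complex of finite rank is a direct sum of \emph{free summands}, which have rank one and zero differential, and of summands of rank two whose differential is the multiplication by some $T^\beta$, $\beta\geq0$. We call the numbers $\beta$ the \emph{exponents} of the complex.

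The next theorem is the structural result behind the Smith-type inequality \cite[Theorem~D]{Sh}. It goes back to \cite{Se, ShZ}, and was extended to semipositive manifolds in \cite{Su, AL}.

\begin{thm}
\label{t:Tate}
Assume that $G^p$ is non-degenerate. There is a differential $\hat d$ on $C(G^p)^{\oplus2}\otimes R$ with the following properties.
\begin{itemize}
\item[(i)] It counts solutions of the Floer equation of $G^p$, for a family of almost complex structures close to a fixed one, weighted by their energy.
\item[(ii)] At $u=0$ it is the differential of the mapping cone of $1-\tau$.
\item[(iii)] If $H_*(C(G))\cong\Lambda_0^b\oplus\bigoplus_i\Lambda_0/T^{\beta_i}$, then the homology of $\hat d$ over $R'$ is the sum of two copies of $(R')^b\oplus\bigoplus_iR'/T^{p\beta_i}$.
\end{itemize}
\end{thm}

\begin{prop}
\label{p:gap}
Assume that $\PP(H^p)$ is finite and that $H$ has gap $L>0$. Then $N(H^p)\geq N(H)$. If equality holds, then $H^p$ has gap $pL$, and for $\ell<pL$ the map
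\[
\HF^\ell(H)\to\HF^\ell(H^p),\qquad \xi\mapsto\xi^p,
\]
is additive on even classes.
\end{prop}

\begin{proof}
Suppose that $C_H$ has $b$ free summands and $m$ exponents. Then $N(H)=b+2m$ and all exponents are at least $L$. Let $G$ be a small perturbation of $H$ with $G^p$ non-degenerate. Each solution counted by $\hat d$ either stays close to a single orbit of $H^p$ or has energy bounded away from zero. Therefore $\hat d$ preserves the module
\[
\hat C:=C'(G^p)^{\oplus2}\otimes R.
\]
By~\eqref{e:lattices}, replacing $C$ by $C'$ changes the exponents by $o(1)$ as $G\to H$, and does not change the number of free summands. By Theorem~\ref{t:Tate}(iii), the complex $\hat C\otimes R'$ has $2b$ free summands and at least $2m$ exponents larger than $pL-o(1)$.

We now regard $\hat d$ as a perturbation of the direct sum differential on $\hat C$ by the off-diagonal term $1-\tau$ and by terms divisible by $u$. The perturbation lemma shows that $\hat C$ is homotopy equivalent to a complex $(C_{H^p}^{\oplus2}\otimes R,\delta)$, which at $u=0$ is the mapping cone of $1-\tau$ on $C_{H^p}$. Comparing ranks gives
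\[
2N(H^p)\geq2b+4m=2N(H).
\]
If equality holds, the summands listed above exhaust this complex over $R'$. Hence $\delta$ is divisible by $T^{pL-o(1)}$. Setting $u=0$, we see that the same is true of $d_{H^p}$ and of $1-\tau$. Letting $G\to H$, we conclude that $H^p$ has gap $pL$ and that $\tau$ is the identity on $\HF^\ell(H^p)$ for $\ell<pL$.

Finally, expand $(\xi+\xi')^p$. The mixed monomials fall into groups of $p$, each group consisting of the cyclic permutations of one monomial. By (F3) the members of a group are equal, so their sum vanishes.
\end{proof}

\section{Supports of Floer classes}
\label{s:supports}

\subsection{Inserting an autonomous Hamiltonian}

We fix a smooth function $\chi:M\to[0,1]$. Let $H$ be a Hamiltonian vanishing for $t$ in an arc around $0\in S^1$. For $s\in\R$, we choose a function $\rho$ on $S^1$ which is supported in this arc and has integral $s$, and we set
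\[
\HF^\ell(H,s):=\HF^\ell\big(H+\rho(t)\chi\big).
\]
We do \emph{not} assume that $\chi$ is preserved by the flow of $H$.

Operations on these groups are defined as follows. Let $\Theta$ be a surface with cylindrical ends, and let $\mathsf H$ be a $1$-form on $\Theta$ with values in $C^\infty(M)$ and with zero curvature. Let $\gamma$ be a real $1$-form on $\Theta$ whose support is disjoint from that of $\mathsf H$. The curvature of $\mathsf H+\chi\gamma$ contains no Poisson bracket of $\chi$ with $\mathsf H$, and is simply $\chi\,d\gamma$. Since $\chi\geq0$, if $d\gamma\leq0$ the solutions of the associated Floer equation do not increase the action, and they define an operation on the groups $\HF^\ell$. The forms $\gamma$ with $d\gamma\leq0$ and given behavior on the ends form a convex set. By the usual homotopy and gluing arguments, the operation does not depend on $\gamma$, and such operations compose.

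On the cylinder, this shows that $\HF^\ell(H,s)$ does not depend on $\rho$, and gives continuation maps
\[
\HF^\ell(H,s)\to\HF^\ell(H,s'),\qquad s\geq s'.
\]

On the pair of pants, the product (F3) is defined by a form $\mathsf H$ supported in two disjoint strips. One strip carries $H$, the other carries $K$, and each joins an input to the output. The complement of the strips is connected, and contains the ray $t=0$ of each of the three ends. We join the rays of the two inputs to the ray of the output by two arcs in this complement. Let $\gamma$ be a closed form dual to these arcs, with weights $s$ and $s'$. We obtain a product
\begin{align}
\label{e:product}
\HF^\ell(H,s)\otimes\HF^\ell(K,s')\to\HF^\ell(H\natural K,s+s').
\end{align}
It agrees with (F3) for $s=s'=0$, and it commutes with the continuation maps in $s$ and $s'$. In terms of cyclic words, the concatenation of $(s\chi)\,H$ and $K\,(s'\chi)$ is the word $H\,K\,(s'\chi)(s\chi)$, in which the two copies of $\chi$ are adjacent.

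\subsection{Supported classes}

For $s\geq0$, we say that a class $\xi\in\HF^\ell(H)$ is $\boldsymbol{(\chi,s)}$\textbf{-supported} when it lies in the image of the continuation map
\[
\kappa:\HF^\ell(H,s)\to\HF^\ell(H,0)=\HF^\ell(H).
\]
Informally, $\xi$ vanishes to order $T^s$ on the set $\{\chi=1\}$.

\begin{lem}
\label{l:product}
If $\xi\in\HF^\ell(H)$ is $(\chi,s)$-supported, then $\xi^p\in\HF^\ell(H^p)$ is $(\chi,ps)$-supported.
\end{lem}

\begin{proof}
If $\xi=\kappa(\zeta)$, then $\xi^p=\kappa(\zeta^p)$, where $\zeta^p\in\HF^\ell(H^p,ps)$ is defined by~\eqref{e:product}.
\end{proof}

The product does not lengthen the window. The next lemma shows that a gap allows us to lengthen it afterwards without losing the support.

\begin{lem}
\label{l:extension}
Assume that $H$ has gap $L$, and let $0<s<\ell<L$. For every even $(\chi,s)$-supported class $\xi\in\HF^\ell(H)$ there is an even $(\chi,s)$-supported class $\xi'\in\HF^{L-s}(H)$ with $\xi'\equiv\xi\bmod T^{\ell-s}$.
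\end{lem}

\begin{proof}
Write $\xi=\kappa(\zeta)$ with $\zeta$ even. By~\eqref{e:onto}, $\xi$ lifts to $\HF^L(H)$, and so
\[
\kappa(\partial_{L,\ell}\zeta)=\partial_{L,\ell}\xi=0.
\]
We may take $\rho\geq0$. Then $H+\rho\chi\geq H\geq H+\rho\chi-\rho$, and by (F2) the multiplication by $T^s$ on $\HF^{L-\ell}(H,s)$ factors through $\kappa$. Hence $T^s\partial_{L,\ell}\zeta=0$.

Let $\bar\zeta\in\HF^{\ell-s}(H,s)$ be the reduction of $\zeta$. The formula for the connecting map in (F1) gives
\[
\partial_{L-s,\ell-s}\bar\zeta=T^s\partial_{L,\ell}\zeta=0.
\]
Thus $\bar\zeta$ lifts to an even class $\zeta'\in\HF^{L-s}(H,s)$, and we set $\xi':=\kappa(\zeta')$.
\end{proof}

\begin{lem}
\label{l:torsion}
Assume that $1-\chi$ has displaceable support. There is a constant $E=E(\chi)$ such that $T^E\xi=0$ for every Hamiltonian $H$, every $s>0$, and every $(\chi,s)$-supported class $\xi\in\HF^s(H)$.
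\end{lem}

\begin{proof}
Let $E_0$ be given by (F5) for $f=1-\chi$. Since $-s\chi=sf-s$, we have $c(-s\chi)<E_0-s$. Hence there is $\alpha'\in\HF^\infty(0,-s)$ with $\Phi(\alpha')=T^{E_0-s}\one$. Let $\alpha\in\HF^\infty(0,-s)$ be the image of $T^{E_0}\one\in\HF^\infty(0,0)$ under continuation. The class $\alpha-T^s\alpha'$ lies in the kernel of $\Phi$, so by (F4) and (F5)
\[
T^{E_0}\alpha=T^{E_0+s}\alpha'.
\]
Write $\xi=\kappa(\zeta)$ with $\zeta\in\HF^s(H,s)$. The product~\eqref{e:product} commutes with continuation, and therefore $\zeta\cdot\alpha=\kappa(\zeta\cdot T^{E_0}\one)=T^{E_0}\xi$. We conclude that
\[
T^{2E_0}\xi=T^{E_0+s}\,\zeta\cdot\alpha'=0,
\]
because $T^s$ annihilates $\HF^s(H)$.
\end{proof}

\section{Finite coverings}
\label{s:coverings}

\subsection{Confinement of Floer trajectories}

A Floer trajectory of bounded energy can only travel a bounded distance in a covering space. We need this fact in a form that assumes nothing about the equation far from the initial orbit. We denote the coordinates on $\R\times S^1$ by $(\sigma,t)$.

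\begin{lem}
\label{l:confinement}
Let $G$ be a non-degenerate Hamiltonian on $M$, let $J$ be a compatible time-dependent almost complex structure, and let $\EE>0$. There is $D_1>0$ with the following property. Let $\hat M\to M$ be a finite covering, and let $w:\R\times S^1\to\hat M$ be a smooth map converging as $\sigma\to-\infty$ to a contractible $1$-periodic orbit of $\hat G$ through a point $z$. Assume that $w$ solves the Floer equation of $(\hat G,\hat J)$ on $\Omega:=w^{-1}(B(z,D_1))$, and that $\int_\Omega|\partial_\sigma w|^2\leq\EE$. Then the image of $w$ is contained in $B(z,D_1)$.
\end{lem}

\begin{proof}
All constants below depend only on $G$, $J$ and $\EE$. Set $r:=\dist(z,w(\cdot))$ and $Z_j:=[j,j+1]\times S^1$.

We first claim that the interval $r(Z_j)\cap[0,D_1-1]$ has length at most a constant $D_0$. Over $\Omega$, the graph of $w$ is holomorphic for an almost complex structure on $\R\times S^1\times\hat M$ which is lifted from the compact manifold $T^2\times M$. Its area over $\Omega\cap([j-1,j+2]\times S^1)$ is at most a constant times $1+\EE$. Choose points of $Z_j$ at which $r$ takes values in $[0,D_1-1]$ spaced by $2$. The open unit balls around the corresponding points of the graph are disjoint, and the part of the graph inside them lies over that region. By the monotonicity lemma \cite{Si}, each ball contains a definite amount of area. This proves the claim.

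Suppose now that $r$ attains the value $D_1-1$, and let $j_*$ be the first index for which this happens on $Z_{j_*}$. Then $Z_j\subset\Omega$ for all $j<j_*$. We call such an index \emph{quiet} when the energy of $w$ on $Z_j$ is less than a small constant $\nu$. At most $\EE/\nu$ indices are not quiet.

A quiet cylinder $Z_j$ contains a loop $w(\sigma_j,\cdot)$ along which $\partial_tw-X_{\hat G}$ has $L^2$-norm $O(\sqrt\nu)$. If $\nu$ is small, the Arzel\`a--Ascoli theorem applied on $M$ shows that this loop is uniformly close to an orbit $y_j\in\PP(\hat G)$. If $j$ and $j+1$ are both quiet, the two loops are at $L^2$-distance $O(\sqrt\nu)$. Distinct elements of $\PP(\hat G)$ are separated by a distance independent of the covering, so $y_j=y_{j+1}$ when $\nu$ is small. Consequently $r$ oscillates by at most $2D_0+2$ on any run of consecutive quiet cylinders.

We add up the oscillations over the quiet runs, the remaining cylinders with $j<j_*$, and $Z_{j_*}$. This gives $D_1-1\leq(\EE/\nu+1)(3D_0+2)$, which is false for large $D_1$.
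\end{proof}

\subsection{Decomposition into supported classes}

\begin{prop}
\label{p:decomposition}
Let $\ell,\eta>0$. Assume that $\PP(H)$ is finite and that the lift of $H$ to every finite covering has gap $\ell$. There is $D>0$ such that, for every finite covering $\hat M\to M$ and every even $\xi\in\HF^\ell(\hat H)$, we can write
\[
T^\eta\xi=\xi_1+\dots+\xi_m,
\]
where $\xi_i$ is even and $(\chi_i,s)$-supported for all $s\geq0$, and $1-\chi_i$ is supported in a ball of radius $D$.
\end{prop}

\begin{proof}
On $M$, we choose a non-degenerate $G$ with $H<G<H+\eta/3$, so close to $H$ that the construction of Section~\ref{ss:isolated} applies and~\eqref{e:lattices} holds with $\eta/3$. We also choose a regular $J$ and the local retractions. We lift all these data to $\hat M$.

By (F2), $T^{\eta/3}\xi$ comes from $H_*(C(\hat G)/T^\ell)$. Let $v$ run over homogeneous bases of the spaces $\HF^\loc(\hat H,x;\F_p)$, $x\in\PP(\hat H)$. Since $\hat H$ has gap $\ell$, the chains $\iota(v)$ are cycles modulo $T^\ell$, and they generate $H_*(C'(\hat G)/T^\ell)$. By~\eqref{e:lattices}, $T^\eta\xi$ is a $\Lambda_0$-linear combination of the images of the even cycles
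\[
\zeta_v:=T^{\eta/3}\iota(v)\in C(\hat G)/T^\ell.
\]
It remains to show that each of these images is supported as claimed.

Let $D_1$ be given by Lemma~\ref{l:confinement} with $\EE=\ell+\eta$. Only the terms with $i\leq\ell/\epsilon$ in~\eqref{e:iota} survive modulo $T^\ell$. In these terms, $h$ preserves the parent of an orbit, and $d_1$ counts Floer trajectories of energy at most $\EE$. Therefore, if $v\in\HF^\loc(\hat H,x;\F_p)$, all the orbits occurring in $\zeta_v$ lie in the ball $B(x(0),D_2)$, for some $D_2$ independent of the covering.

Set $D:=D_1+D_2+2$ and $B:=B(x(0),D-1)$. Choose $\chi:\hat M\to[0,1]$ vanishing on $B$, with $1-\chi$ supported in $B(x(0),D)$. For $s\geq0$, let $G_s\geq\hat G+\rho\chi$ be a non-degenerate Hamiltonian equal to $\hat G$ on $B$, where $\rho\geq0$ has integral $s$. We choose regular Floer data for $G_s$, and a regular monotone homotopy from $G_s$ to $\hat G$, which agree with $(\hat G,\hat J)$ on $B$. This is possible because the solutions contained in $B$ are already regular.

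Consider a Floer trajectory of $G_s$, or a continuation trajectory, which starts at an orbit occurring in $\zeta_v$ and has weight $T^a$ with $a<\ell$. Its energy is at most $a$, so by Lemma~\ref{l:confinement} it stays in $B$. The same holds for the trajectories of $\hat G$. Hence the two Floer differentials agree on $\zeta_v$ modulo $T^\ell$, and $\zeta_v$ is a cycle in $C(G_s)/T^\ell$. Inside $B$ the continuation equation is translation invariant, so its rigid solutions are stationary. Thus the continuation map sends $\zeta_v$ to itself. Since $G_s>\hat H+\rho\chi$, the image of $\zeta_v$ in $\HF^\ell(\hat H)$ comes from $\HF^\ell(\hat H,s)$.
\end{proof}

\subsection{Examples of virtually displaceable manifolds}
\label{ss:examples}

\begin{lem}
\label{l:residual}
Assume that $M$ has a regular covering $\tilde M$, with residually finite deck group $\Gamma$, in which every compact set can be displaced by a compactly supported Hamiltonian isotopy. Then $M$ is virtually displaceable.
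\end{lem}

\begin{proof}
Given $D$, choose a compact set $K\subset\tilde M$ containing a $\Gamma$-translate of every ball of radius $D$. Choose an isotopy displacing $K$, supported in a compact set $K'\supset K$. Only finitely many $g\in\Gamma\setminus\{1\}$ satisfy $gK'\cap K'\neq\varnothing$. Let $\Gamma_0$ be a normal subgroup of finite index containing none of them. Then $K'$ and all its translates embed in $\hat M=\tilde M/\Gamma_0$, and the corresponding isotopies descend to $\hat M$. They displace all the balls of radius $D$.
\end{proof}

By a theorem of McDuff \cite{Mc}, a simply connected complete K\"ahler manifold of non-positive curvature is symplectomorphic to the standard $\R^{2n}$. Hence Lemma~\ref{l:residual} applies to compact quotients of Hermitian symmetric spaces of non-compact type, whose fundamental groups are linear and thus residually finite. It is clear from the definition that a product is virtually displaceable as soon as one factor is.

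\begin{lem}
\label{l:fibration}
A closed symplectic fibration $M\to S$ over a surface of positive genus is virtually displaceable.
\end{lem}

\begin{proof}
Fix an area form on $S$. The universal covering of $S$ has infinite area, and so admits global Darboux coordinates $(q_1,q_2)$ ranging over $\R^2$. Let $\tilde M\to\R^2$ be the pulled-back fibration, and regard $q_1$ and $q_2$ as functions on $\tilde M$. Since the fibers are symplectic, the Poisson bracket $\{q_1,q_2\}$ vanishes nowhere. It is invariant under deck transformations, because these preserve $dq_1\wedge dq_2$. Hence its absolute value lies between two positive constants.

The Hamiltonian flow of $q_2$ preserves $q_2$ and moves $q_1$ monotonically, with speed between these constants. As the fibers are compact, the flow is complete and displaces any given compact set in finite time. We cut off $q_2$ outside the region swept out in this time, and apply Lemma~\ref{l:residual} to the residually finite group $\pi_1(S)$.
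\end{proof}

\section{Existence of periodic points}
\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $H_j:=H^{p^j}$, and assume that all the sets $\PP(H_j)$ are finite. By Proposition~\ref{p:gap}, the sequence $N(H_j)$ is non-decreasing. Suppose by contradiction that it is bounded. After replacing $H$ by an iterate, we may assume that it is constant. The same is then true of $N(\hat H_j)$ on every finite covering.

All lifts of $H$ have the same gap $\epsilon=\epsilon(H)$. We set
\[
\mu:=\frac{\epsilon}{2p+1},\qquad s_j:=\mu p^j.
\]
By Proposition~\ref{p:gap} and induction, on every finite covering and for all $j\geq0$:
\begin{itemize}
\item[(a)] $\hat H_j$ has gap $(2p+1)s_j$;
\item[(b)] the map $\HF^{2ps_j}(\hat H_j)\to\HF^{2ps_j}(\hat H_{j+1})$, $\xi\mapsto\xi^p$, is additive on even classes.
\end{itemize}

Consider the number
\[
\bar c:=\inf\big\{p^{-j}c(\hat H_j)\ \big|\ j\geq0,\ \hat M\to M\text{ a finite covering}\big\},
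\]
which is finite by (F4). We choose an index $k$ and a finite covering such that
\begin{align}
\label{e:almost_optimal}
c(\hat H_k)<p^k\bar c+\tfrac14s_k.
\end{align}
Let $D$ be given by Proposition~\ref{p:decomposition} for the Hamiltonian $H_k$, with $\ell=2ps_k$ and $\eta=s_k/4$. There is another finite covering of $M$ in which all balls of radius $D$ are displaceable. We fix a finite covering $\hat M$ dominating both. Balls of radius $D$ in $\hat M$ are still displaceable, and~\eqref{e:almost_optimal} still holds by~\eqref{e:transfer}. From now on we work on $\hat M$.

Set $a:=\bar c+\mu/2$. By~\eqref{e:almost_optimal}, there is an even class $e\in\HF^\infty(\hat H_k)$ such that $e_k:=T^\eta e$ satisfies $\Phi(e_k)=T^{ap^k}\one$. We define $e_{j+1}:=e_j^p$, so that
\begin{align}
\label{e:units}
e_j\in\HF^\infty(\hat H_j),\qquad \Phi(e_j)=T^{ap^j}\one,\qquad\forall j\geq k.
\end{align}
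Proposition~\ref{p:decomposition}, applied to the reduction of $e$, provides functions $\chi_1,\dots,\chi_m$ such that each $1-\chi_i$ has displaceable support. These functions stay fixed for the rest of the proof.

We claim that for every $j\geq k$ there are even classes $\xi_{j,i}\in\HF^{2ps_j}(\hat H_j)$, $i=1,\dots,m$, such that
\begin{align}
\label{e:induction}
\xi_{j,i}\text{ is }(\chi_i,s_j)\text{-supported},
\qquad
\sum_{i=1}^m\xi_{j,i}\equiv e_j\bmod T^{s_j}.
\end{align}
For $j=k$ this follows from Proposition~\ref{p:decomposition}. Assume that it holds for some $j$. By (a) and~\eqref{e:onto}, there is an even class $\theta$ such that
\[
\sum_{i=1}^m\xi_{j,i}=e_j+T^{s_j}\theta\quad\text{in }\HF^{2ps_j}(\hat H_j).
\]
We take $p$-th powers. By (b), and since $2ps_j=2s_{j+1}$,
\begin{align}
\label{e:Frobenius}
\sum_{i=1}^m\xi_{j,i}^p=e_{j+1}+T^{s_{j+1}}\theta^p\quad\text{in }\HF^{2s_{j+1}}(\hat H_{j+1}).
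\end{align}
By Lemma~\ref{l:product}, $\xi_{j,i}^p$ is $(\chi_i,s_{j+1})$-supported. By (a), we may apply Lemma~\ref{l:extension} to it with
\[
s=s_{j+1},\qquad \ell=2s_{j+1},\qquad L=(2p+1)s_{j+1}.
\]
We obtain an even $(\chi_i,s_{j+1})$-supported class $\xi_{j+1,i}\in\HF^{2ps_{j+1}}(\hat H_{j+1})$ with $\xi_{j+1,i}\equiv\xi_{j,i}^p\bmod T^{s_{j+1}}$. Together with~\eqref{e:Frobenius}, this proves~\eqref{e:induction} for $j+1$.

Let $E$ be the largest of the constants $E(\chi_i)$ of Lemma~\ref{l:torsion}. It does not depend on $j$. The reduction of $\xi_{j,i}$ to $\HF^{s_j}(\hat H_j)$ is $(\chi_i,s_j)$-supported, and is therefore annihilated by $T^E$. By~\eqref{e:induction},
\[
T^Ee_j\equiv0\bmod T^{s_j}.
\]
By (F1), $T^Ee_j$ is divisible by $T^{s_j}$ in $\HF^\infty(\hat H_j)$. In view of~\eqref{e:units}, this means that
\[
c(\hat H_j)\leq ap^j+E-s_j=p^j\big(\bar c-\tfrac\mu2\big)+E.
\]
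For large $j$ this contradicts the definition of $\bar c$. Hence $N(H_j)\to\infty$.

For the last assertion of the theorem, suppose that only finitely many points are contractible fixed points of the maps $\phi^{p^j}$. Then all the sets $\PP(H_j)$ are finite. For large $j$, every orbit in $\PP(H_{j+1})$ is the $p$-th iterate of an orbit in $\PP(H_j)$, and none of the latter has a non-trivial $p$-th root of unity among its Floquet multipliers. Under this condition, a theorem of Ginzburg and G\"urel \cite{GG10} asserts that an isolated orbit and its $p$-th iterate have isomorphic local Floer homology, up to a shift of degree; see also \cite{ShZ, Sh} for coefficients in $\F_p$. Thus $N(H_j)$ is eventually constant, contrary to what we have just proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fibration}]
By Lemma~\ref{l:fibration}, $M$ is virtually displaceable, and so Theorem~\ref{t:main} applies.
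\end{proof}

\begin{thebibliography}{BSWX26}

\bibitem[AL25]{AL}
M.~S. Atallah and H.~Lou, \emph{On the Hofer--Zehnder conjecture for semipositive symplectic manifolds}, J. Mod. Dyn. \textbf{21} (2025), 755--804.

\bibitem[BSWX26]{BSWX}
S.~Bai, E.~Shelukhin, N.~Wilkins, and G.~Xu, \emph{Quantum Steenrod powers and Hamiltonian maps}, arXiv:2607.25960, 2026.

\bibitem[CGG13]{CGG}
M.~Chance, V.~L. Ginzburg, and B.~Z. G\"urel, \emph{Action-index relations for perfect Hamiltonian diffeomorphisms}, J. Symplectic Geom. \textbf{11} (2013), 449--474.

\bibitem[\c{C}GG22]{CiGG}
E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel, \emph{Another look at the Hofer--Zehnder conjecture}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\bibitem[EP06]{EP}
M.~Entov and L.~Polterovich, \emph{Quasi-states and symplectic intersections}, Comment. Math. Helv. \textbf{81} (2006), 75--99.

\bibitem[FH03]{FH}
J.~Franks and M.~Handel, \emph{Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. \textbf{7} (2003), 713--756.

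\bibitem[Gin10]{Gi}
V.~L. Ginzburg, \emph{The Conley conjecture}, Ann. of Math. \textbf{172} (2010), 1127--1180.

\bibitem[GG09]{GG09}
V.~L. Ginzburg and B.~Z. G\"urel, \emph{Action and index spectra and periodic orbits in Hamiltonian dynamics}, Geom. Topol. \textbf{13} (2009), 2745--2805.

\bibitem[GG10]{GG10}
\bysame, \emph{Local Floer homology and the action gap}, J. Symplectic Geom. \textbf{8} (2010), 323--357.

\bibitem[GG12]{GG12}
\bysame, \emph{Conley conjecture for negative monotone symplectic manifolds}, Int. Math. Res. Not. (2012), 1748--1767.

\bibitem[GG15]{GG15}
\bysame, \emph{The Conley conjecture and beyond}, Arnold Math. J. \textbf{1} (2015), 299--337.

\bibitem[GG19]{GG19}
\bysame, \emph{Conley conjecture revisited}, Int. Math. Res. Not. (2019), 761--798.

\bibitem[GGM15]{GGMac}
V.~L. Ginzburg, B.~Z. G\"urel, and L.~Macarini, \emph{On the Conley conjecture for Reeb flows}, Internat. J. Math. \textbf{26} (2015), 1550047.

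\bibitem[GGM21]{GGM}
V.~L. Ginzburg, B.~Z. G\"urel, and M.~Mazzucchelli, \emph{On the spectral characterization of Besse and Zoll Reeb flows}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{38} (2021), 549--576.

\bibitem[Hei12]{He}
D.~Hein, \emph{The Conley conjecture for irrational symplectic manifolds}, J. Symplectic Geom. \textbf{10} (2012), 183--202.

\bibitem[Hin09]{Hi}
N.~Hingston, \emph{Subharmonic solutions of Hamiltonian equations on tori}, Ann. of Math. \textbf{170} (2009), 529--560.

\bibitem[HS95]{HS}
H.~Hofer and D.~Salamon, \emph{Floer homology and Novikov rings}, The Floer memorial volume, Progr. Math., vol. 133, Birkh\"auser, 1995, pp.~483--524.

\bibitem[LM96]{LM}
F.~Lalonde and D.~McDuff, \emph{The classification of ruled symplectic $4$-manifolds}, Math. Res. Lett. \textbf{3} (1996), 769--778.

\bibitem[McD88]{Mc}
D.~McDuff, \emph{The symplectic structure of K\"ahler manifolds of nonpositive curvature}, J. Differential Geom. \textbf{28} (1988), 467--475.

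\bibitem[MS12]{MS}
D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second ed., Amer. Math. Soc. Colloq. Publ., vol.~52, 2012.

\bibitem[SZ92]{SZ}
D.~Salamon and E.~Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992), 1303--1360.

\bibitem[Sei15]{Se}
P.~Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. \textbf{25} (2015), 942--1007.

\bibitem[She22]{Sh}
E.~Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. \textbf{195} (2022), 775--839.

\bibitem[ShZ21]{ShZ}
E.~Shelukhin and J.~Zhao, \emph{The $\mathbb Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. \textbf{19} (2021), 1101--1188.

\bibitem[Sik94]{Si}
J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, Holomorphic curves in symplectic geometry, Progr. Math., vol. 117, Birkh\"auser, 1994, pp.~165--189.

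\bibitem[Sug21]{Su}
Y.~Sugimoto, \emph{On the Hofer--Zehnder conjecture for non-contractible periodic orbits in Hamiltonian dynamics}, arXiv:2102.05273, 2021.

\bibitem[TV23]{TV}
D.~Tonkonog and U.~Varolgunes, \emph{Super-rigidity of certain skeleta using relative symplectic cohomology}, J. Topol. Anal. \textbf{15} (2023), 57--105.

\bibitem[Ush10]{Us10}
M.~Usher, \emph{The sharp energy-capacity inequality}, Commun. Contemp. Math. \textbf{12} (2010), 457--473.

\bibitem[Ush13]{Us13}
\bysame, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 57--128.

\bibitem[UZ16]{UZ}
M.~Usher and J.~Zhang, \emph{Persistent homology and Floer--Novikov theory}, Geom. Topol. \textbf{20} (2016), 3333--3430.

\end{thebibliography}

\end{document}
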